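\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\n}{\mathsf{n}}
\newcommand{\dv}{\operatorname{div}}
\allowdisplaybreaks

\begin{document}
\title{Nonlinear stability of the Couette flow for the Oldroyd-B model at arbitrary Weissenberg number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
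We study the three-dimensional Oldroyd-B model near the Couette flow, in $\T\times\R\times\T$ and in $\R^3$. We prove that this flow is asymptotically stable in Sobolev spaces for all Reynolds and Weissenberg numbers. Neither solvent viscosity nor stress diffusion is needed, so the upper-convected Maxwell fluid is included. The admissible size of the perturbation is polynomial in the parameters, and it does not shrink when the solvent viscosity tends to zero. In the periodic case the non-planar modes decay exponentially, and we find the optimal decay rates of the velocity and the stress.
\end{abstract}

\noindent{\bf Keywords.} Oldroyd-B model, Maxwell fluid, Couette flow, nonlinear stability, zero viscosity.

\noindent{\bf AMS Subject Classification (2020):} 35Q35, 76A10, 76E05, 35B40.

\tableofcontents

\section{Introduction}

The subject of this paper is the stability of simple shear for the incompressible Oldroyd-B system \cite{Old}
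\begin{equation}\label{OB}
\begin{cases}
\partial_tv+v\cdot\nabla v+\nabla P=\epsilon\Delta v+\kappa\dv A,\qquad \dv v=0,\\
\partial_tA+v\cdot\nabla A+\beta(A-I)=(\nabla v)A+A(\nabla v)^\top+\mu\Delta A,
\end{cases}
\end{equation}
in $\Omega=\T\times\R\times\T$, where $\T=\R/2\pi\mathbb Z$, or in $\Omega=\R^3$. The unknowns are the velocity $v$, the pressure $P$ and the symmetric conformation tensor $A$, and $(\nabla v)_{ij}=\partial_jv_i$. The constants are the solvent viscosity $\epsilon\ge0$, the stress diffusivity $\mu\ge0$, the elastic modulus $\kappa>0$ and the relaxation rate $\beta>0$. For $\epsilon=\mu=0$ one obtains the upper-convected Maxwell (UCM) fluid.

Let $L=e_1\otimes e_2$. The Couette flow is the steady solution
\[
v_*=Lx=(x_2,0,0)^\top,\qquad A_*=I+\beta^{-1}(L+L^\top)+2\beta^{-2}e_1\otimes e_1 .
\]
Its Weissenberg number is $1/\beta$ and its Reynolds number is $1/\nu$, where $\nu=\epsilon+\kappa/\beta$. The perturbation $(u,\tau)=(v-v_*,A-A_*)$ obeys
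\begin{equation}\label{pert}
\begin{cases}
\cD u+Lu+\nabla p=\epsilon\Delta u+\kappa\dv\tau,\qquad\dv u=0,\\
\cD\tau+\beta\tau-\mu\Delta\tau=L\tau+\tau L^\top+(\nabla u)A+A(\nabla u)^\top,\\
(u,\tau)|_{t=0}=(u_0,\tau_0),
\end{cases}
\end{equation}
with $\cD=\partial_t+x_2\partial_1+u\cdot\nabla$. We ask whether small solutions of \eqref{pert} are global and decay when no parameter is assumed small. We first recall what is known.

\subsection*{Stability of the rest state}
Global small solutions for $\epsilon>0$ go back to Guillop\'e and Saut \cite{GS1}. Zhu \cite{Zhu} removed the relaxation term by working with the solenoidal part of $\dv\tau$. For $\epsilon=0$ and $\mu>0$, global solutions were constructed by Elgindi and Rousset \cite{ER} and by Elgindi and Liu \cite{EL}. Huang, Wang, Wen and Zi \cite{HWWZ} treated the cases $\epsilon>0$ and $\mu>0$ together. They used a closed linear system for $u$ and $(-\Delta)^{-1/2}\PP\dv\tau$, where $\PP$ is the Leray projector, and found optimal decay rates that do not depend on the viscosity. For recent developments see \cite{CFLW,HNNP,LLY}.

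\subsection*{Stability of the Couette flow}
For Newtonian fluids the Couette flow becomes fragile as $\epsilon\to0$. For the two-dimensional Euler equations, asymptotic stability requires Gevrey regularity \cite{BM,DM}. In three dimensions the lift-up effect makes the inviscid flow unstable \cite{EP}. For the Navier--Stokes equations in $\T\times\R\times\T$, stability was proved for Sobolev perturbations of size $\epsilon^{3/2}$ by Bedrossian, Germain and Masmoudi \cite{BGM}, and of size $\epsilon$ by Wei and Zhang \cite{WZ}.

The viscoelastic problem dates from Gorodtsov and Leonov \cite{GL}, who computed the spectrum of the inertialess UCM flow in a channel. Renardy \cite{R92} proved linear stability in that case. With inertia or solvent viscosity, the evidence for linear stability is largely numerical \cite{RR,WRR}. Page and Zaki \cite{PZ14,PZ15} analysed linear disturbances in terms of vorticity and polymer torque, including the Kelvin modes of the unbounded flow.

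On the nonlinear side, Guillop\'e and Saut \cite{GS2} studied one-dimensional perturbations. Dostal\'ik, Pr\r{u}\v{s}a and T\r{u}ma \cite{DPT} treated steady flows of the related Giesekus fluid at small Reynolds and Weissenberg numbers. Doering, Eckhardt and Schumacher \cite{DES} showed that the classical energy method fails for the Oldroyd-B Couette flow, however small the Reynolds number. At large Weissenberg number there is strong transient growth \cite{JK}, and a subcritical instability has been predicted \cite{MvS}. We refer to \cite{RT} for a survey.

\medskip
To the best of our knowledge, the situation is therefore as follows.
\begin{itemize}
\item Nonlinear stability under multidimensional perturbations has not been proved at large Weissenberg number, with or without walls.
\item For the UCM fluid there is the further difficulty that the equations are quasilinear and have no smoothing term.
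\end{itemize}
We settle the problem without walls, for all values of the parameters.

\subsection{Main results}
Fix $m>7/2$, and let $\Theta\ge2$ be any number such that
\begin{equation}\label{Theta}
\Theta^{-1}\le\beta,\kappa\le\Theta,\qquad0\le\epsilon,\mu\le\Theta .
\end{equation}
We always assume that $\dv u_0=0$ and that $\tau_0$ is symmetric. Put
\[
\|(u,\tau)\|_{(m)}=\|u\|_{H^{m+1}}+\|\tau\|_{H^m}+\|\dv\tau\|_{H^m}.
\]
A \emph{solution} of \eqref{pert} is a distributional solution that is continuous in time with values in $L^2$, and for which $\|(u,\tau)\|_{(m)}$ and $\|\nabla p\|_{L^2}$ are locally bounded in time. On $\T\times\R\times\T$ we write $\bar g(x_2)$ for the average of $g$ over $(x_1,x_3)$, and $\tilde g=g-\bar g$.

\begin{theorem}[Stability in $\T\times\R\times\T$]\label{T1}
There are $N_0>N_1>0$, depending only on $m$, with the following property. If \eqref{Theta} holds and
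\[
\varepsilon_0:=\|(u_0,\tau_0)\|_{(m)}\le\Theta^{-N_0},
\]
then \eqref{pert} has a unique global solution. For $t\ge0$ and $\gamma=2^{-10}\Theta^{-2}$,
\[
\|(u,\tau)(t)\|_{(m)}\le\Theta^{N_1}\varepsilon_0,\qquad
\|\tilde u(t)\|_{H^1}+\|\tilde\tau(t)\|_{L^2}\le\Theta^{N_1}\varepsilon_0e^{-\gamma t}.
\]
Moreover, $\|(u,\tau)(t)\|_{L^2}\to0$ as $t\to\infty$.
\end{theorem}

\begin{theorem}[Optimal decay rates]\label{T2}
In the setting of Theorem \ref{T1}, suppose also that $\bar u_0,\bar\tau_0\in L^1(\R)$.

\noindent{\rm(i)} There is $C$, depending only on $m$, $\Theta$ and $\|(\bar u_0,\bar\tau_0)\|_{L^1}$, such that
\[
\|\nabla^ku(t)\|_{L^2}\le C(1+t)^{-\frac14-\frac k2}\ \ (k=0,1,2),\qquad
\|\nabla^k\tau(t)\|_{L^2}\le C(1+t)^{-\frac34-\frac k2}\ \ (k=0,1).
\]

\noindent{\rm(ii)} Let $M=\int_\R\bar u_0\,dx_2$ and $\Gamma=(4\pi\nu t)^{-1/2}e^{-x_2^2/4\nu t}$. For the same values of $k$ and for $j=1,3$, as $t\to\infty$,
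\[
t^{\frac14+\frac k2}\|\nabla^k(u-M\Gamma)\|_{L^2}\to0,\qquad
t^{\frac34+\frac k2}\|\nabla^k(\tau_{j2}-\beta^{-1}M_j\partial_2\Gamma)\|_{L^2}\to0 .
\]
In particular, if $M\ne0$, the inequalities in {\rm(i)} can be reversed for large $t$, with a constant $c(\Theta,|M|)>0$ in place of $C$.
\end{theorem}

\begin{theorem}[Stability in $\R^3$]\label{T3}
There are $N_0>N_1>0$, depending only on $m$, with the following property. If \eqref{Theta} holds and
\[
\varepsilon_1:=\|(u_0,\tau_0)\|_{(m)}+\|(\hat u_0,\hat\tau_0)\|_{L^\infty}\le\Theta^{-N_0},
\]
then \eqref{pert} has a unique global solution in $\R^3$, and
\[
\|(u,\tau)(t)\|_{(m)}\le\Theta^{N_1}\varepsilon_1(1+t)^{-1/4}.
\]
\end{theorem}

\begin{remark}
Every choice of $\beta,\kappa>0$ and $\epsilon,\mu\ge0$ satisfies \eqref{Theta} for some $\Theta$. For fixed $\beta$ and $\kappa$, the threshold and the rates are uniform as $\epsilon,\mu\to0$. Thus elasticity alone arrests the lift-up instability of the Euler equations, at finite regularity. The two-dimensional problem in $\T\times\R$ is a special case of Theorem \ref{T1}.
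\end{remark}

\begin{remark}
A subcritical transition of the unbounded flow needs a perturbation of at least polynomial size in the parameters. We have not optimized $N_0$, and we do not claim that the rate in Theorem \ref{T3} is sharp. The channel problem is not treated here. Walls can matter: for $\mu>0$, the computations in \cite{BPK} exhibit an instability localized at the wall.
\end{remark}

\subsection{Ingredients of the proof}
The central idea is taken from \cite{HWWZ}: the dissipation missing from the velocity equation is visible in the pair $(u,\PP\dv\tau)$. A first obstacle is that $A_*$ is far from $I$ and that \eqref{pert} contains large linear terms with no sign. However, $f=\dv\tau$ satisfies the exact equation
\begin{equation}\label{feq}
\cD f+\beta f-\mu\Delta f=Lf+A:\nabla^2u+f\cdot\nabla u ,
\end{equation}
a form of an identity used by Renardy \cite{R85} for steady flows. Hence the linearized system for $(u,f)$ is still closed. With $\sigma=\PP f$ and $\rho=f-\sigma$, it is triangular in the order
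\[
\rho\ \longrightarrow\ (u_2,\sigma_2)\ \longrightarrow\ (u_1,\sigma_1),\,(u_3,\sigma_3)\ \longrightarrow\ \tau .
\]
Each pair $(u_j,\sigma_j)$ is a damped wave, and a cross term as in \cite{SK,HWWZ} gives it a strict Lyapunov function. The lift-up term lies off the diagonal.

On the diagonal, the shear leaves a growth rate of order $|\xi_1|/|\xi|$. We absorb it with a Fourier weight, in the spirit of the multipliers in \cite{BGM}. Our weight is an exponentially discounted average along the sheared frequency. It is independent of time and Lipschitz on the sphere, so it commutes with the quasilinear terms without loss of derivatives. This is what allows $\epsilon=\mu=0$.

The low frequencies are treated through the Green matrix. In $\R^3$ the lift-up effect costs one power of $t$, and the resulting decay is just enough to close the Duhamel estimate.

\medskip
Section \ref{S2} contains the linear analysis. Global existence and uniqueness are proved in Section \ref{S3}, and the decay rates in the periodic case in Section \ref{S4}.

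We call a positive constant \emph{admissible} if it lies in $[\Theta^{-N},\Theta^N]$ for some $N=N(m)$. Unless stated otherwise, the constants in Sections \ref{S2} and \ref{S3} are admissible, including those implied by $\lesssim$ and $\simeq$.

\section{Analysis of the linearized system}\label{S2}

Let $\cT=\partial_t+x_2\partial_1$. On the Fourier side, $\cT$ is the derivative along the lines $\xi(t)=\xi_0-t\xi_{0,1}e_2$, and we denote this derivative by a dot. For a symbol $\psi$ we have $\dot\psi=-\xi_1\partial_{\xi_2}\psi$ and $\cT\psi(D)=\psi(D)\cT+\dot\psi(D)$. Put
\[
b(\xi)=|\xi_1|/|\xi|,\qquad q(\xi)=\xi\cdot A_*\xi .
\]
If $\xi_1\ne0$, then $b(\xi(s))\le(1+(s-s_0)^2)^{-1/2}$ with $s_0=\xi_{0,2}/\xi_1$. Direct computation gives
\begin{equation}\label{lines}
\frac1{1+t}\le\frac{|\xi(t)|}{|\xi_0|}\le1+t,\qquad\int_0^tb\,ds\le2\log(1+t),\qquad
\int_0^t|\xi|^2ds\ge\frac{t|\xi_0|^2+t^3\xi_1^2}{20}.
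\end{equation}
We have $2q-|\xi|^2=\xi_1^2+(2\xi_1/\beta+\xi_2)^2+\xi_3^2$. Also $|e_2\cdot A_*\xi|\le\sqrt q$, because $(A_*)_{22}=1$. Therefore
\begin{equation}\label{q}
\tfrac12|\xi|^2\le q\lesssim|\xi|^2,\qquad|\dot q|\le2\sqrt2\,bq .
\end{equation}

\subsection{The auxiliary system}
Let $\QQ=I-\PP$, with symbol $\xi\otimes\xi/|\xi|^2$, and set
\[
f=\dv\tau,\qquad\sigma=\PP f,\qquad\rho=\QQ f,\qquad U=(u,\sigma,\rho,\tau).
\]
For $V=(z,y,r,a)$, consisting of three vectors and a matrix, define the Fourier multiplier
\[
\cL V=\begin{pmatrix}
-\epsilon|\xi|^2z+\kappa y+(2\xi_1\xi/|\xi|^2-e_1)z_2\\
-(\beta+\mu|\xi|^2)y-qz+(y_2+r_2)e_1-Br\\
-(\beta+\mu|\xi|^2)r+Br\\
-(\beta+\mu|\xi|^2)a+La+aL^\top+i(z\otimes A_*\xi+A_*\xi\otimes z)
\end{pmatrix},
\]
where $B=|\xi|^{-2}\big((I-2\QQ)\dot\xi\big)\otimes\xi$ and $\dot\xi=-\xi_1e_2$. Note that $|B|=b$. Define also the bilinear map
\[
\cN(U,V)=\big(-\PP(u\cdot\nabla z),\ \PP S,\ \QQ S,\ -u\cdot\nabla a+(\nabla z)\tau+\tau(\nabla z)^\top\big),
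\]
where $S=-u\cdot\nabla(y+r)+\tau:\nabla^2z+(\sigma+\rho)\cdot\nabla z$.

\begin{lemma}\label{L-aux}
Every solution of \eqref{pert} satisfies \eqref{feq} and
\begin{equation}\label{aux}
\cT U=\cL U+\cN(U,U).
\end{equation}
\end{lemma}
\begin{proof}
Take the divergence of the equation for $A$ in \eqref{OB}. Since $\dv v=0$,
\begin{gather*}
\partial_j(v_k\partial_kA_{ij})-\partial_j(A_{ik}\partial_kv_j)=v\cdot\nabla f_i,\\
\partial_j(A_{kj}\partial_kv_i)=A:\nabla^2u_i+f\cdot\nabla u_i+(Lf)_i .
\end{gather*}
This proves \eqref{feq}.

From $\dot\xi=-L^\top\xi$ we get $\dot\QQ+\QQ L=B$. Moreover $Bu=0$ and $Bf=B\rho$. Substituting \eqref{feq} into $\cT\rho=\QQ\cT f+\dot\QQ f$ gives the third row of \eqref{aux}. The second row follows from $\sigma=f-\rho$. For the first row, use $\cT u=\PP\cT u-\dot\QQ u=\PP\cT u+\QQ Lu$. The fourth row is the equation for $\tau$.
\end{proof}

\subsection{A Lyapunov function}
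Let $\theta=\Theta^{-2}/32$, $\theta_\xi=\theta\min\{1,4|\xi|^2\}$ and $J=\operatorname{diag}(\beta/4,1,1)$. For complex numbers $z,y$ put
\[
\cH(z,y)=q|z|^2+\kappa|y|^2+2\theta_\xi\operatorname{Re}(z\bar y).
\]
We have $\theta_\xi\le\theta\sqrt{8q}$, so $\cH$ lies between $\frac12$ and $\frac32$ times $q|z|^2+\kappa|y|^2$. For $V=(z,y,r,a)$ define
\[
\n_0=|r|,\qquad\n_1^2=\cH(z_2,y_2),\qquad\n_2^2=\cH(z_1,y_1)+\cH(z_3,y_3),\qquad\n_3=|JaJ|,
\]
with the Frobenius norm on matrices. Since $JLJ^{-1}=\frac\beta4L$,
\begin{equation}\label{J}
|J(La+aL^\top)J|\le\tfrac\beta2|JaJ| .
\end{equation}

\begin{lemma}\label{L-lyap}
Let $\dot V=\cL V$ along a line $\xi(t)\neq0$. Then, for $i=0,\dots,3$,
\begin{equation}\label{rough}
\n_i(t)\lesssim(1+t)^{17}\exp\Big(-\frac13\int_0^t\theta_\xi\,ds\Big)\sum_{j\le i}\n_j(0).
\end{equation}
There is also an admissible $d\le1$ such that $\cE_\xi(V)=\sum_id^{2i}\n_i^2$ satisfies
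\begin{equation}\label{lyap}
\frac12\frac{d}{dt}\cE_\xi(V)+\frac{d^4}4\epsilon|\xi|^4|z|^2\le\Big(7b-\frac\theta4\Big)\cE_\xi(V)\qquad\text{for }|\xi|\ge\tfrac12 .
\end{equation}
\end{lemma}
\begin{proof}
Consider first the scalar system
\begin{equation}\label{pair}
\dot z=-\epsilon|\xi|^2z+\kappa y,\qquad\dot y=-(\beta+\mu|\xi|^2)y-qz .
\end{equation}
With the coefficients of $\cH$ frozen, $\frac12\dot\cH$ equals
\[
-\epsilon|\xi|^2q|z|^2-\kappa(\beta+\mu|\xi|^2)|y|^2+\theta_\xi\Big[\kappa|y|^2-q|z|^2-\big(\beta+(\epsilon+\mu)|\xi|^2\big)\operatorname{Re}(z\bar y)\Big].
\]
By \eqref{Theta}, \eqref{q} and $\theta_\xi\le\min\{\theta,8\theta q\}$, we have $\theta_\xi\le\beta/4$ and
\begin{align*}
\theta_\xi\beta|z||y|&\le\tfrac14\kappa\beta|y|^2+\tfrac14\theta_\xi q|z|^2,\\
\theta_\xi\epsilon|\xi|^2|z||y|&\le\tfrac14\kappa\beta|y|^2+\tfrac12\epsilon|\xi|^2q|z|^2,\\
\theta_\xi\mu|\xi|^2|z||y|&\le\kappa\mu|\xi|^2|y|^2+\tfrac14\theta_\xi q|z|^2.
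\end{align*}
So the frozen derivative satisfies
\begin{equation}\label{frozen}
\tfrac12\dot\cH\le-\tfrac13\theta_\xi\cH-\tfrac14\epsilon|\xi|^4|z|^2 .
\end{equation}

By \eqref{q} and $|\dot\theta_\xi|\le2b\theta_\xi$, the variation of the coefficients adds at most $(2\sqrt2+1)b\cH$. For the pair $(z_2,y_2)$, the term $2\xi_1\xi_2|\xi|^{-2}z_2$ in $\dot z_2$ adds at most $2\sqrt2\,b\cH$. The sum of these contributions is less than $7b\cH$.

The pair $(z_2,y_2)$ is otherwise forced only by $r$. The pairs $(z_1,y_1)$ and $(z_3,y_3)$ are forced only by $z_2,y_2,r$, and $a$ is forced only by $z$. Using $|B|=b$ for $r$ and \eqref{J} for $a$, we find an admissible $C_*\ge1$ with
\begin{equation}\label{tri}
\frac12\frac d{dt}\n_i^2\le\Big(7b-\frac{\theta_\xi}3\Big)\n_i^2+C_*\n_i\sum_{j<i}\n_j .
\end{equation}
For $i=1,2$ the viscous term of \eqref{frozen} may be kept on the right.

Integrating \eqref{tri} for $i=0,1,2,3$ in turn and using \eqref{lines} gives \eqref{rough}. For \eqref{lyap}, take $d=\theta/(18C_*)$. The sum of the coupling terms is then at most $\frac32C_*d\,\cE_\xi=\frac\theta{12}\cE_\xi$.
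\end{proof}

The next weight removes the term $7b$. Fix a smooth radial function $\chi$ with $0\le\chi\le1$, $\chi=0$ for $|\xi|\le1/2$ and $\chi=1$ for $|\xi|\ge1$.

\begin{lemma}\label{L-weight}
For $l\in\{0,m\}$ there is a real, even, locally Lipschitz symbol $w_l$ such that
\begin{gather*}
w_l\simeq\chi\langle\xi\rangle^l,\qquad|\xi||\nabla w_l|\lesssim\langle\xi\rangle^l,\\
|\dot w_l-\omega_lw_l|\lesssim|\dot\chi|,\qquad|\omega_l|\lesssim1,\qquad\omega_l\le-7b+\theta/8,
\end{gather*}
for some real even symbol $\omega_l$.
\end{lemma}
\begin{proof}
For $0<\delta\le1$ let
\[
\phi(\xi)=\int_0^\infty e^{-\delta s}\,b(\xi-s\xi_1e_2)\,ds .
\]
This function is even and homogeneous of degree zero, and $\dot\phi=-b+\delta\phi$. Splitting the integral at $|s-s_0|=1/\delta$ gives $0\le\phi\le1+2\log(3/\delta)$. Since $|\nabla b|\le1/|\xi|$, \eqref{lines} gives
\[
|\xi||\nabla\phi|\le\int_0^\infty e^{-\delta s}(1+s)^2ds\le5\delta^{-3}.
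\]
Let $K=m+7$, and choose an admissible $\delta$ with $K\delta(1+2\log(3/\delta))\le\theta/8$. Then $1\le e^{K\phi}\le e^K(3/\delta)^{2K}\lesssim1$. The symbols
\[
w_l=\chi|\xi|^le^{K\phi},\qquad\omega_l=l\,\xi\cdot\dot\xi/|\xi|^2+K\dot\phi
\]
have all the stated properties.
\end{proof}

\subsection{The low-frequency part}
The following bound on the Green matrix is needed only in $\R^3$. We write $u(s),\tau(s)$ for the Fourier transforms at the point $\xi(s)$.

\begin{proposition}\label{P-low}
Let $(u,\tau)$ solve the linearization of \eqref{pert}. If $|\xi(t)|\le1$ and $\xi_1\neq0$, then
\[
|u(t)|+|\tau(t)|\lesssim(1+t)e^{-c(t|\xi_0|^2+t^3\xi_1^2)}\big(|u(0)|+|\xi_0||\tau(0)|\big)+e^{-ct}\big(|u(0)|+|\tau(0)|\big).
\]
\end{proposition}
\begin{proof}
Let $R\le1$ be a small admissible constant, fixed below.

\smallskip\noindent{\bf Step 1: $\max_{[0,t]}|\xi|\ge R$.}
The maximum is attained at an endpoint, so $|\xi(s)|\ge R/2$ on an interval of length $t/4$. Hence $\int_0^t\theta_\xi\,ds\ge\theta R^2t/4$. We also have
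\[
(\n_0+\n_1+\n_2)(0)\lesssim|\xi_0|(|u(0)|+|\tau(0)|),\qquad|\xi_0|\le(1+t)|\xi(t)|\le1+t.
\]
Thus \eqref{rough} bounds $|u(t)|+|\tau(t)|$ by $Ce^{-ct}(|u(0)|+|\tau(0)|)$.

\smallskip
From now on $|\xi|\le R$ on $[0,t]$. Put
\[
h=(\xi_1^2+\xi_3^2)^{1/2},\qquad D_0=|u(0)|+|\xi_0||\tau(0)|,\qquad E(s)=\exp\Big(-\frac\kappa{4\beta}\int_0^s|\xi|^2\Big).
\]
We take $R$ so small that $\kappa R^2/(4\beta)\le\beta/8$.

\smallskip\noindent{\bf Step 2: the component $u_2$.}
The third row of $\cL$ gives $|\rho(s)|\le(1+s)^2e^{-\beta s}|\xi_0||\tau(0)|$. Therefore
\[
|B\rho|\le(1+s)^3e^{-\beta s}h|\tau(0)|.
\]
The function $\Phi=|\xi|^2u_2$ satisfies
\[
\dot\Phi=-\epsilon|\xi|^2\Phi+\kappa|\xi|^2\sigma_2,\qquad
\dot\sigma_2=-(\beta+\mu|\xi|^2)\sigma_2-\frac q{|\xi|^2}\Phi-(B\rho)_2 .
\]
Let $\Psi$ solve
\[
\dot\Psi=\frac q{|\xi|^2}-\big(\beta+(\mu-\epsilon)|\xi|^2\big)\Psi+\kappa|\xi|^2\Psi^2,\qquad\Psi(0)=\frac1{4\beta}.
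\]
By \eqref{q}, the interval $[1/(4\beta),2|A_*|/\beta]$ is invariant for small $R$. With $\sigma'=\sigma_2+\Psi\Phi$ the system becomes triangular:
\[
\dot\sigma'=-(\beta+\mu|\xi|^2-\kappa|\xi|^2\Psi)\sigma'-(B\rho)_2,\qquad
\dot\Phi=-(\epsilon+\kappa\Psi)|\xi|^2\Phi+\kappa|\xi|^2\sigma' .
\]

The second component of a vector orthogonal to $\xi$ is at most $h/|\xi|$ times its length. So $|\Phi(0)|\le h|\xi_0||u(0)|$ and $|\sigma_2(0)|\le h|\tau(0)|$. For small $R$ we get first
\[
|\sigma'(s)|\lesssim e^{-\beta s/2}h\big(|\xi_0||u(0)|+|\tau(0)|\big),
\]
and then, using $|\xi(s)|\le(1+s)|\xi_0|$,
\begin{equation}\label{u2}
|\Phi(s)|\lesssim h|\xi_0|E(s)D_0,\qquad
|u_2(s)|+|f_2(s)|\lesssim\Big(\frac{h|\xi_0|}{|\xi(s)|^2}E(s)+e^{-\beta s/2}\Big)D_0 .
\end{equation}

\smallskip\noindent{\bf Step 3: the remaining components.}
The constant unit vector $e_\perp=(\xi_3,0,-\xi_1)/h$ is orthogonal to $\xi$ and to $e_2$, hence to $B\rho$. So $z=u\cdot e_\perp$ and $y=\sigma\cdot e_\perp$ solve \eqref{pair} with forcing terms bounded by $|u_2|$ and $|f_2|$. For $z'=z+\kappa y/\beta$ this yields
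\begin{align*}
\tfrac d{ds}|z'|&\le-\tfrac\kappa{2\beta}|\xi|^2|z'|+C|\xi|^2|y|+C(|u_2|+|f_2|),\\
\tfrac d{ds}|y|&\le-\beta|y|+C|\xi|^2(|z'|+|y|)+|f_2| .
\end{align*}
Let $Y=|z'|+\frac\kappa{4\beta C}|y|$. For small $R$,
\[
\dot Y\le-\frac\kappa{4\beta}|\xi|^2Y+C'(|u_2|+|f_2|).
\]

We claim that $\int_0^th|\xi_0||\xi|^{-2}ds\le2\pi t$. If $|\xi_0|\ge2|\xi_1|t$, this follows from $|\xi(s)|\ge|\xi_0|/2$. Otherwise it follows from $\int_\R h|\xi|^{-2}ds=\pi/|\xi_1|$. Hence \eqref{u2} gives $Y(t)\lesssim(1+t)E(t)D_0$.

Since $|u|^2=|z|^2+|\Phi|^2/(h|\xi|)^2$, we conclude from \eqref{lines} and \eqref{u2} that
\[
|u(t)|\lesssim(1+t)E(t)D_0 .
\]
The same bound holds at all earlier times. By \eqref{J}, $\frac d{ds}|J\tau J|\le-\frac\beta2|J\tau J|+C|u|$, so
\[
|\tau(t)|\lesssim e^{-\beta t/2}|\tau(0)|+(1+t)E(t)D_0 .
\]
The last inequality in \eqref{lines} finishes the proof.
\end{proof}

\section{Global existence and uniqueness}\label{S3}

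We construct smooth solutions for $\epsilon,\mu>0$,  bound them uniformly, and then pass to the limit.

\begin{proposition}[Local existence]\label{P-loc}
Let $\epsilon,\mu>0$ and $(u_0,\tau_0)\in H^\infty$. Then \eqref{pert} has a maximal solution in $C([0,T^*);H^\infty)$. If $T^*<\infty$, its $H^3$ norm is unbounded.
\end{proposition}
\begin{proof}
In this proof the constants may depend on $\epsilon$ and $\mu$. Use the first and fourth rows of \eqref{aux}, with $\sigma=\PP\dv\tau$. By \eqref{lines}, the propagators of $\cT-\epsilon\Delta$ and $\cT-\mu\Delta$ map $H^{k-1}$ to $H^k$ with norm $O(t^{-1/2})$ for $t\le1$. For $k\ge3$, all other terms are bounded in $H^{k-1}$ by $C(1+\|(u,\tau)\|_{H^3})\|(u,\tau)\|_{H^k}$. The contraction principle gives existence, persistence of regularity and the continuation criterion. The constraint is preserved because $(\cT-\epsilon\Delta)\dv u=0$.
\end{proof}

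Let $X^l$ be the space of those $V=(z,y,r,a)$ with $\PP z=z$, $\PP y=y$, $\QQ r=r$ and finite norm
\[
\|V\|_l=\|z\|_{H^{l+1}}+\|(y,r,a)\|_{H^l}.
\]
We use the same norm for unconstrained quadruples. Note that $\|U\|_m\simeq\|(u,\tau)\|_{(m)}$.

\subsection{Commutator estimates}
The principal part of $V\mapsto\cN(U,V)$ is
\[
\cK V=-u\cdot\nabla V+(0,\ \tau:\nabla^2z,\ 0,\ 0).
\]

\begin{lemma}\label{L-comm}
Let $l\in\{0,m\}$, and let $\psi$ be a locally Lipschitz scalar symbol with $|\psi|+|\xi||\nabla\psi|\lesssim\langle\xi\rangle^l$. For $V\in X^l$,
\begin{align}
\|\psi(D)\cN(U,V)-\cK\psi(D)V\|_0&\lesssim\|U\|_m\|V\|_l,\label{comm}\\
\|\cN(V,U)\|_0&\lesssim\|U\|_m\|V\|_0 .\label{swap}
\end{align}
\end{lemma}
\begin{proof}
By considering the regions $|\xi-\xi'|\le|\xi'|/2$ and $|\xi-\xi'|>|\xi'|/2$ separately, we obtain
\[
|\psi(\xi)-\psi(\xi')||\xi'|\lesssim|\xi-\xi'|\langle\xi'\rangle^l+\langle\xi-\xi'\rangle^m\langle\xi'\rangle^{l+1-m}.
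\]
As $\langle\xi\rangle^{1-m}$ is square integrable, Young's inequality gives
\begin{equation}\label{basic}
\|[\psi(D),g]\nabla g'\|_{L^2}\lesssim\|g\|_{H^m}\|g'\|_{H^l}.
\end{equation}
The same holds for the symbols $\psi\PP$ and $\psi\QQ$. It also holds for $\xi_j\psi\PP$, with $(m,l)$ replaced by $(m+1,l+1)$.

Because $\PP z=z$, $\PP(y+r)=y$ and $\QQ(y+r)=r$, the four components of the expression in \eqref{comm} are
\begin{gather*}
-[\psi\PP,u_k]\partial_kz,\\
-[\psi\PP,u_k]\partial_k(y+r)+[\psi\PP,\tau_{jk}]\partial_j\partial_kz+\psi\PP(f\cdot\nabla z),\\
-[\psi\QQ,u_k]\partial_k(y+r)+[\psi\QQ,\tau_{jk}]\partial_j\partial_kz+\psi\QQ(f\cdot\nabla z),\\
-[\psi,u_k]\partial_ka+\psi\big((\nabla z)\tau+\tau(\nabla z)^\top\big).
\end{gather*}
They are bounded in $L^2$ by \eqref{basic} and the product rule $H^m\cdot H^l\subset H^l$. For the $H^1$ norm of the first component, use
\[
\partial_j[\psi\PP,u_k]\partial_kz=[\partial_j\psi\PP,u_k]\partial_kz-(\partial_ju_k)\psi\partial_kz .
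\]
Finally, \eqref{swap} follows from H\"older's inequality, since $\nabla u$, $f$ and $\tau$ belong to $H^m\subset W^{1,\infty}$.
\end{proof}

\subsection{Damping of the high frequencies}
\begin{proposition}\label{P-high}
There is an admissible $\delta_1>0$ with the following property. Let $U$ come from a solution of \eqref{pert} with $\|U\|_m\le\delta_1$ on $[0,T]$. Let $l\in\{0,m\}$, and let $V\in L^\infty(0,T;X^{l+2})$ solve
\[
\cT V=\cL V+\cN(U,V)+F .
\]
Then, for $t\le T$,
\begin{equation}\label{high}
\|\chi(D)V(t)\|_l\lesssim e^{-2\gamma t}\|V(0)\|_l+\int_0^te^{-2\gamma(t-s)}\Big(\|U\|_m\|V\|_l+\|F\|_l+\|\dot\chi(D)V\|_0\Big)ds .
\end{equation}
On $\T\times\R\times\T$ the last term vanishes.
\end{proposition}
\begin{proof}
On $\T\times\R\times\T$, $\xi_1\ne0$ implies $|\xi|\ge1$, so $\dot\chi=0$.

Put $Z=w_l(D)V$, and let $z,y,r,a$ now denote the components of $Z$. By Lemmas \ref{L-weight} and \ref{L-comm},
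\begin{equation}\label{Zeq}
\cT Z=(\cL+\omega_l(D))Z+\cK Z+G,\qquad\|G\|_0\lesssim\|U\|_m\|V\|_l+\|F\|_l+\|\dot\chi(D)V\|_0 .
\end{equation}
The spectrum of $Z$ lies in $|\xi|\ge1/2$, where $\theta_\xi=\theta$. Thus, up to the Plancherel constant, the integral of $\cE_\xi(\hat Z)$ over all frequencies is
\[
\cE_*=\|r\|_{L^2}^2+\sum_{j=1}^3d_j\int\big(A_*\nabla z_j\cdot\nabla z_j+\kappa y_j^2+2\theta z_jy_j\big)dx+d^6\|JaJ\|_{L^2}^2,
\]
with $d_2=d^2$ and $d_1=d_3=d^4$. We replace $A_*$ by $A$ and define
\[
\cE=\cE_*+\sum_jd_j\int\tau\nabla z_j\cdot\nabla z_j\,dx .
\]
For small $\delta_1$ we have $\cE\simeq\cE_*\simeq\|Z\|_0^2\simeq\|\chi(D)V\|_l^2$. The integrations by parts below that involve $x_2\partial_1$ are justified by passing to the coordinates $(x_1-tx_2,x_2,x_3)$.

\smallskip\noindent{\bf Step 1: the derivative of $\cE_*$.}
The linear terms in \eqref{Zeq} are estimated by \eqref{lyap} and the bound $\omega_l\le-7b+\theta/8$. Since $\dv u=0$, the transport term in $\cK Z$ contributes $O(\|\nabla u\|_{L^\infty}\|\nabla z\|_{L^2}^2)$. The term $\tau:\nabla^2z$ contributes
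\[
\sum_jd_j\int(\kappa y_j+\theta z_j)\,\tau:\nabla^2z_j\,dx,
\]
and the part containing $\theta z_j$ is harmless after one integration by parts. Hence
\begin{equation}\label{E1}
\begin{split}
\frac12\frac d{dt}\cE_*\le{}&-\frac\theta8\cE_*-\frac{d^4}4\epsilon\|\nabla^2z\|_{L^2}^2+\kappa\sum_jd_j\int y_j\,\tau:\nabla^2z_j\,dx\\
&+C\delta_1\|Z\|_0^2+C\|Z\|_0\|G\|_0 .
\end{split}
\end{equation}

\smallskip\noindent{\bf Step 2: the correction term.}
We have
\[
\frac12\frac d{dt}\int\tau\nabla z_j\cdot\nabla z_j
=\frac12\int(\cD\tau)\nabla z_j\cdot\nabla z_j+\int\tau\nabla z_j\cdot\big(\nabla\cD z_j-(\nabla v)^\top\nabla z_j\big).
\]
Equation \eqref{pert} and $m>7/2$ give $\|\cD\tau\|_{L^\infty}\lesssim\delta_1$. By \eqref{Zeq}, $\cD z_j$ equals $\epsilon\Delta z_j+\kappa y_j$ plus a term whose $H^1$ norm is $\lesssim\|Z\|_0+\|G\|_0$. Moreover,
\[
\int\tau\nabla z_j\cdot\nabla(\epsilon\Delta z_j+\kappa y_j)=-\int(\epsilon\Delta z_j+\kappa y_j)(\tau:\nabla^2z_j+f\cdot\nabla z_j).
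\]
It follows that
\begin{equation}\label{E2}
\begin{split}
\frac12\frac d{dt}\int\tau\nabla z_j\cdot\nabla z_j\le{}&-\kappa\int y_j\,\tau:\nabla^2z_j
+C\delta_1\big(\epsilon\|\nabla^2z\|_{L^2}^2+\|Z\|_0^2\big)\\
&+C\|Z\|_0\|G\|_0 .
\end{split}
\end{equation}

Multiply \eqref{E2} by $d_j$, sum over $j$ and add \eqref{E1}. The integrals $\int y_j\,\tau:\nabla^2z_j$, which would lose a derivative, cancel. For small admissible $\delta_1$ we arrive at
\[
\frac12\frac d{dt}\cE\le-\frac\theta{16}\cE+C\sqrt\cE\,\|G\|_0 .
\]
Since $\theta/16=2\gamma$, this gives \eqref{high}.
\end{proof}

\subsection{The a priori estimate in $\T\times\R\times\T$}
We first average \eqref{pert} over $(x_1,x_3)$. The constraint gives $\bar u_2=0$. Put
\[
g=\overline{(\nabla\tilde u)\tilde\tau+\tilde\tau(\nabla\tilde u)^\top-\tilde u\cdot\nabla\tilde\tau},\qquad h_j=\overline{\tilde u_2\tilde u_j},\qquad\bar A=A_*+\bar\tau .
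\]
Then
\begin{equation}\label{taubar}
(\partial_t+\beta-\mu\partial_2^2)\bar\tau=L\bar\tau+\bar\tau L^\top+\partial_2\bar u\otimes\bar Ae_2+\bar Ae_2\otimes\partial_2\bar u+g .
\end{equation}
In particular $(\partial_t+\beta-\mu\partial_2^2)\bar\tau_{22}=g_{22}$, and for $j=1,3$,
\begin{equation}\label{mean}
\begin{cases}
(\partial_t-\epsilon\partial_2^2)\bar u_j-\kappa\partial_2\bar\tau_{j2}=-\partial_2h_j,\\
(\partial_t+\beta-\mu\partial_2^2)\bar\tau_{j2}-\partial_2\bar u_j=\ell_j,
\end{cases}
\qquad\ell_j=g_{j2}+(\delta_{j1}+\partial_2\bar u_j)\bar\tau_{22}.
\end{equation}

\begin{lemma}\label{L-mean}
After decreasing $\delta_1$, every solution with $\|U\|_m\le\delta_1$ on $[0,T]$ satisfies, on $[0,T]$,
\[
\|\tilde U\|_0+\|\partial_2h_j\|_{L^2}+\|\ell_j\|_{L^2}\lesssim\varepsilon_0e^{-\gamma t},\qquad\|\bar u\|_{L^2}\lesssim\varepsilon_0 .
\]
\end{lemma}
\begin{proof}
Let $V=\partial_1U$ or $V=\partial_3U$. Then $\chi(D)V=V$, $V\in L^\infty(0,T;X^2)$, and
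\[
\cT V=\cL V+\cN(U,V)+\cN(V,U).
\]
By \eqref{high} with $l=0$ and \eqref{swap},
\[
\|V(t)\|_0\lesssim\varepsilon_0e^{-2\gamma t}+\delta_1\int_0^te^{-2\gamma(t-s)}\|V(s)\|_0\,ds .
\]
For small $\delta_1$ this implies $\|V(t)\|_0\lesssim\varepsilon_0e^{-\gamma t}$. Poincar\'e's inequality in $(x_1,x_3)$ gives the bound on $\tilde U$.

Next, $\|g\|_{L^2}+\|\partial_2h_j\|_{L^2}\lesssim\|U\|_m\|\tilde U\|_0$. As $\beta\ge2\gamma$, the equation for $\bar\tau_{22}$ gives $\|\bar\tau_{22}\|_{L^2}\lesssim\varepsilon_0e^{-\gamma t}$, and the bound on $\ell_j$ follows. Finally, \eqref{mean} yields
\[
\frac d{dt}\big(\|\bar u_j\|_{L^2}^2+\kappa\|\bar\tau_{j2}\|_{L^2}^2\big)^{1/2}\le\|\partial_2h_j\|_{L^2}+\sqrt\kappa\,\|\ell_j\|_{L^2},
\]
which we integrate in time.
\end{proof}

Now let the solution be smooth, and suppose that $\mathcal M:=\sup_{[0,T]}\|U\|_m\le\delta_1$. Taking $V=U$ and $l=m$ in \eqref{high} gives
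\[
\|\chi(D)U\|_m\lesssim\varepsilon_0+\mathcal M^2 .
\]
Frequencies $|\xi|<1$ occur only in the average. So Lemma \ref{L-mean} gives $\|u\|_{H^1}\lesssim\varepsilon_0+\mathcal M^2$. By \eqref{pert} and \eqref{J},
\begin{equation}\label{tauL2}
\frac d{dt}\|J\tau J\|_{L^2}+\frac\beta2\|J\tau J\|_{L^2}\lesssim\|\nabla u\|_{L^2},
\end{equation}
and hence $\|\tau\|_{L^2}\lesssim\varepsilon_0+\mathcal M^2$. Since $\|U\|_m\lesssim\|\chi(D)U\|_m+\|(u,\tau)\|_{L^2}$, we obtain
\begin{equation}\label{boot1}
\mathcal M\lesssim\varepsilon_0+\mathcal M^2 .
\end{equation}

\subsection{The a priori estimate in $\R^3$}
Consider a smooth solution, and suppose now that
\[
\mathcal M:=\sup_{[0,T]}(1+t)^{1/4}\|U(t)\|_m\le\delta_1 .
\]
The map $\xi_0\mapsto\xi(t)$ preserves Lebesgue measure. For $j=0,1$, scaling gives
\[
\Big\|(1+t)|\xi_0|^je^{-c(t|\xi_0|^2+t^3\xi_1^2)}\Big\|_{L^2(\{|\xi(t)|\le1\})}\lesssim(1+t)^{-\frac14-\frac j2}.
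\]
The nonlinear term in the equation for $u$ is $-\PP\dv(u\otimes u)$, and its Fourier transform is $O(|\xi|\,\|U\|_m^2)$. The nonlinear term in the equation for $\tau$ has $L^1$ norm $O(\|U\|_m^2)$. In the first term of Proposition \ref{P-low}, both therefore carry a factor $|\xi_0|$. In the second term we use $|\xi_0|\le1+t$. Duhamel's formula gives
\begin{align*}
\|(\hat u,\hat\tau)(t)\|_{L^2(|\xi|\le1)}&\lesssim\varepsilon_1(1+t)^{-\frac14}+\mathcal M^2\int_0^t(1+t-s)^{-\frac34}(1+s)^{-\frac12}ds\\
&\lesssim(\varepsilon_1+\mathcal M^2)(1+t)^{-\frac14}.
\end{align*}
This controls both $\|(1-\chi(D))U\|_m$ and $\|\dot\chi(D)U\|_0$. Inserting it into \eqref{high}, with $V=U$ and $l=m$, we get the same bound for $\|\chi(D)U\|_m$. Therefore
\begin{equation}\label{boot2}
\mathcal M\lesssim\varepsilon_1+\mathcal M^2 .
\end{equation}

\subsection{Proof of Theorems \ref{T1} and \ref{T3}}
\noindent{\bf Existence.}
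Replace the data by $e^{\Delta/n}(u_0,\tau_0)$, and $\epsilon,\mu$ by $\max\{\epsilon,1/n\}$, $\max\{\mu,1/n\}$. This preserves \eqref{Theta} and does not increase $\varepsilon_0$ or $\varepsilon_1$. Let $N_0$ be large. By \eqref{boot1} or \eqref{boot2} and continuity in time, the solutions $U^n$ of Proposition \ref{P-loc} are global. They satisfy $\mathcal M\lesssim\varepsilon_0$, respectively $\mathcal M\lesssim\varepsilon_1$, uniformly in $n$ and $T$.

By \eqref{aux}, $\|\cT U^n\|_{m-2}$ is uniformly bounded as well. So a subsequence converges locally uniformly and weakly-$*$ in $L^\infty(0,\infty;X^m)$. The limit is a solution with the same bounds. In the periodic case, Lemma \ref{L-mean} applies to it and gives the exponential decay.

\smallskip\noindent{\bf Uniqueness.}
Let $U'$ be any other solution with the same data. Then $V=U-U'$ solves
\[
\cT V=\cL V+\cN(U,V)+\cN(V,U').
\]
By \eqref{high} and \eqref{swap}, on each bounded time interval
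\[
\|\chi(D)V(t)\|_0\le C\int_0^t\|V\|_0\,ds,
\]
where $C$ now depends on $U'$. The function $(1-\chi(D))V$ has bounded spectrum, so Lemma \ref{L-comm} with $\psi=1-\chi$ gives $\|\cT(1-\chi(D))V\|_{L^2}\le C\|V\|_0$. Hence $\|V(t)\|_0\le C\int_0^t\|V\|_0\,ds$, and $V=0$.

\smallskip\noindent{\bf Convergence in the periodic case.}
Let $\eta$ be the variable dual to $x_2$, and let $Y$ be the Fourier transform of $(\bar u_j,\bar\tau_{j2})^\top$. Then \eqref{mean} reads
\begin{equation}\label{Y}
\partial_tY=\mathcal A(\eta)Y+\begin{pmatrix}-i\eta\hat h_j\\ \hat\ell_j\end{pmatrix},\qquad
\mathcal A(\eta)=\begin{pmatrix}-\epsilon\eta^2&i\kappa\eta\\ i\eta&-\beta-\mu\eta^2\end{pmatrix}.
\end{equation}
The homogeneous system is \eqref{pair} at $\xi=(0,\eta,0)$, with $z=Y_1$ and $y=i\eta Y_2$. Thus \eqref{frozen} gives
\begin{equation}\label{semi}
|e^{t\mathcal A(\eta)}|\lesssim e^{-c\min\{1,\eta^2\}t}.
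\end{equation}
The forcing belongs to $L^1(0,\infty;L^2)$ by Lemma \ref{L-mean}. Dominated convergence shows that $\|\bar u(t)\|_{L^2}\to0$. By interpolation $\|u(t)\|_{H^1}\to0$, and then $\|\tau(t)\|_{L^2}\to0$ by \eqref{tauL2}. \qed

\section{Decay estimates for the nonlinear system}\label{S4}

In this section we prove Theorem \ref{T2}. The constants may depend on $m$, $\Theta$ and $\|(\bar u_0,\bar\tau_0)\|_{L^1}$, but not otherwise on $\epsilon$ or $\mu$.

\subsection{Upper bounds}
Interpolating between the bounds on $\|\tilde U\|_0$ and $\|U\|_m$ gives $\|\tilde U\|_3\le Ce^{-ct}$. So only the averages have to be estimated. The same bound shows that $\|g\|_{L^1\cap H^2}$ and $\|h_j\|_{L^1\cap H^3}$ decay exponentially. By its equation, so does $\|\bar\tau_{22}\|_{L^1\cap H^2}$. Hence, for some $c_1>0$,
\begin{equation}\label{force}
\|h_j\|_{L^1\cap H^3}+\|\ell_j\|_{L^1\cap H^2}\le Ce^{-c_1t}.
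\end{equation}

The eigenvalues of $\mathcal A(\eta)$ solve $(\lambda+\epsilon\eta^2)(\lambda+\beta+\mu\eta^2)+\kappa\eta^2=0$. For $|\eta|\le R$ with $R$ small they are real, and
\[
\lambda_+=-\nu\eta^2+O(\eta^4),\qquad\lambda_-=-\beta+O(\eta^2).
\]
We fix $R$ so that $\nu\eta^2/2\le-\lambda_+\le c_1/2$ and $\lambda_-\le-\beta/2$. Then
\[
e^{t\mathcal A}=e^{\lambda_+t}\,\frac{\mathcal A-\lambda_-}{\lambda_+-\lambda_-}+O(e^{-\beta t/2}),\qquad
\frac{\mathcal A-\lambda_-}{\lambda_+-\lambda_-}=\begin{pmatrix}1&i\kappa\eta/\beta\\ i\eta/\beta&0\end{pmatrix}+O(\eta^2).
\]
As in \cite{HWWZ}, the row that corresponds to the stress carries an extra factor $\eta$.

By \eqref{force}, the two components of the forcing in \eqref{Y} are $O(|\eta|e^{-c_1t})$ and $O(e^{-c_1t})$. Duhamel's formula therefore gives, for $|\eta|\le R$,
\begin{equation}\label{asym}
\begin{split}
Y_1(t,\eta)&=e^{\lambda_+t}\big(Y_1(0,\eta)+O(|\eta|)\big)+O(e^{-ct}),\\
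Y_2(t,\eta)&=e^{\lambda_+t}\big(i\eta\beta^{-1}Y_1(0,\eta)+O(\eta^2)\big)+O(e^{-ct}).
\end{split}
\end{equation}
For the remaining frequencies, \eqref{semi} and \eqref{force} give
\begin{equation}\label{tail}
\|\langle\eta\rangle^2Y(t)\|_{L^2(|\eta|\ge R)}\le Ce^{-ct}.
\end{equation}
Since $Y_1(0,\cdot)$ is bounded, \eqref{asym} and \eqref{tail} prove the bounds in (i) for $\bar u$ and for $\bar\tau e_2$.

For the full stress we use \eqref{taubar} and \eqref{J}. For $k=0,1$,
\[
\frac d{dt}\|J\partial_2^k\bar\tau J\|_{L^2}+\frac\beta2\|J\partial_2^k\bar\tau J\|_{L^2}
\le C\big(\|\partial_2^{k+1}\bar u\|_{L^2}+\|\partial_2^k\bar\tau e_2\|_{L^2}+\|g\|_{H^1}\big).
\]
The right side is at most $C(1+t)^{-\frac34-\frac k2}$, and Gronwall's inequality completes the proof of (i).

\subsection{Asymptotic profiles and lower bounds}
Put $\eta=\zeta/\sqrt t$ in \eqref{asym}. As $t\to\infty$, we have $\lambda_+t\to-\nu\zeta^2$ and $Y_1(0,\eta)\to M_j$. Also $e^{\lambda_+t}\le e^{-\nu\zeta^2/2}$. Dominated convergence and \eqref{tail} give
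\begin{gather*}
t^{\frac14+\frac k2}\big\|\eta^k(Y_1-M_je^{-\nu\eta^2t})\big\|_{L^2}\to0,\\
t^{\frac34+\frac k2}\big\|\eta^k(Y_2-i\eta\beta^{-1}M_je^{-\nu\eta^2t})\big\|_{L^2}\to0 .
\end{gather*}
Since $\bar u_2=0$ and $\tilde U$ decays exponentially, these are the limits claimed in (ii). Finally, $\|\partial_2^k\Gamma\|_{L^2}$ is a positive numerical multiple of $(\nu t)^{-\frac14-\frac k2}$, and $\nu\le\Theta+\Theta^2$. The lower bounds for $M\ne0$ follow. \qed

\end{document}
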